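\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmm}[thrm]{Lemma}
\newtheorem{prpstn}[thrm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Primes with digits in any set of dimension greater than $6/7$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $\cD$ be any set of more than $q^{6/7}$ digits in base $q$ which satisfies two mild coprimality conditions. We show that the number of primes with all their digits in $\cD$ has the expected order of magnitude. If $\#\cD>q^{8/9}$ we obtain an asymptotic formula. The base need not be large.

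No $\ell^1$ bound for the Fourier transform is used. Our Type II estimate comes from a variance bound for Gram matrices attached to blocks of digits. We combine it with an estimate for the divisor function, which comes from the spectral gap for congruence subgroups.
\end{abstract}
\maketitle

\section{Introduction}
Let $q\ge2$ and $\cD\subseteq\{0,\dots,q-1\}$, and let $\cA(x)$ be the set of positive integers up to $x$ whose base $q$ digits all lie in $\cD$. It has about $x^{\alpha}$ elements, where $\alpha=\log\#\cD/\log q$ is the \emph{dimension}. We call $\cD$ \emph{admissible} if it contains a digit coprime to $q$ and the differences of its elements have greatest common divisor 1. One then expects $(\kappa_\cD+o(1))\#\cA(x)/\log x$ primes in $\cA(x)$, where
\[
\kappa_\cD=\frac{q}{\varphi(q)}\cdot\frac{\#\{d\in\cD:(d,q)=1\}}{\#\cD}.
\]

Dartyge and Mauduit \cite{DM} found almost primes in such sets. Maynard \cite{May} obtained the expected order of magnitude for primes when $q=10$ and one digit is excluded. Karwatowski extended this to all $q\ge10$ in \cite{Kar}, and has also treated $q=9$ with the digit 0 or 8 excluded (see \cite[Remark 1.3]{Huang}). For sufficiently large $q$, Maynard \cite{May,May2} allowed $q^{23/80}$ arbitrary excluded digits, with an asymptotic formula for $q^{1/4-\epsilon}$ of them, and Granville's account \cite{Gra} allows $q^{2/5}/5$. When the permitted digits form an initial or final interval, $q^{57/80}$ of them suffice in a large base \cite{May}. These arguments all need the Fourier transform of the set to be unusually small on average.

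We give a criterion which depends only on how many digits are permitted.

\begin{thrm}\label{thrm:Main}
Let $q\ge2$ and let $\cD$ be admissible.
\begin{enumerate}
\item If $\#\cD>q^{6/7}$, then for all sufficiently large $x$ we have
\[
\frac{9}{10}\,\kappa_\cD\frac{\#\cA(x)}{\log x}\le\#\{p\in\cA(x)\}\le\frac53\,\kappa_\cD\frac{\#\cA(x)}{\log x}.
\]
\item If $\#\cD>q^{8/9}$, then as $x\to\infty$ we have
\[
\#\{p\in\cA(x)\}=(\kappa_\cD+o(1))\frac{\#\cA(x)}{\log x}.
\]
\end{enumerate}
\end{thrm}

Thus in a large base almost all the digits may be excluded, in any admissible way. For example, any admissible set of 373 digits in base 1000 gives infinitely many primes. Part (1) allows one excluded digit for $q\ge5$ and two for $q\ge8$. Part (2) gives the asymptotic formula predicted in \cite{May} for base 10, even with two excluded digits. The proof needs no computer calculation.

We expect the asymptotic formula to hold for every admissible $\cD$, and we do not prove this. In particular, we do not reach one excluded digit in base 3 or 4, or three excluded decimal digits. For an initial or final interval of digits in a large base, the exponents in \cite{May} are better than ours.

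\section{Outline}
Let $\nu$ be the normalized indicator function of our set in $[0,X)$, and suppose that its dimension exceeds $1-\beta$. The mean square of $\nu$ is then below $X^\beta$. Away from very small major arcs, we use only this fact and the factorization of $\nu$ over blocks of digits.

Consider a sum $\sum a_mb_n\nu(mn)$ with $m$ of size $M$. Let $U$ be a power of $q$. Replacing $n$ by $n+Uj$ with $j<R$ essentially changes only the digits of $mn$ between the scales $U$ and $UMR$. This is the carry property exploited by Mauduit and Rivat \cite{MR}, and we call these digits a \emph{window}. We regard the weight on the window as a matrix indexed by $m$ and $j$. The entries of its Gram matrix are sums of dilates of periodic functions. As in the classical work of G\'al \cite{Gal}, their variance is controlled by counting coincidences between products of two integers.

The mean of the Gram matrix has large eigenvalues, which come from frequencies near rationals. We therefore estimate only the minor arc part of the weight on the window. The major arc part has a smaller mean square, which lets us enlarge the window and repeat. For small $M$ we use two windows at once. When $\beta=1/7$ this gives the Type II range $[X^{1/7},X^{2/7}]$.

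Our Type I estimate has level below $X^{1/2}$, so it says too little about products of two large primes. Instead we estimate $\sum_n\tau(n)\nu(ln)$ on average over $l\le X^{1/7}$. After Cauchy--Schwarz this becomes a question about a long horocycle on a congruence cover of the modular surface. The use of the spectral gap here is in the spirit of Venkatesh \cite{Ven}. Grimmelt and Merikoski \cite{GM} treat twisted divisor correlations by related means, and J.~Kim \cite{JKim} studies the divisor function on integers with one missing digit.

We can then sum both $1$ and $\tau(n)$ over the elements of our set with no prime factor up to $X^{2/7}$. The function $2-\tau(n)/2$ equals $1$, $0$ and $-2$ on products of one, two and three distinct primes, and this gives the lower bound. When $\beta=1/9$ the Type II range extends to $X^{1/3}$ and products of three primes do not occur.

\section{Notation}
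Throughout, $X=q^k$ is large and $\cL=\log X$. We write $\#\cD=q^{1-\beta+\delta}$ with $\delta>0$. Here $\beta=1/7$, except in one case in Section \ref{sec:TypeII}, needed only for part (2) of the theorem, where $\beta=1/9$. We fix $\epsilon>0$ sufficiently small in terms of $\delta$. Implied constants may depend on $q$, $\cD$ and $\epsilon$.

We write $e(\theta)=e^{2\pi i\theta}$, $\tau$ for the divisor function, $c_r$ for the Ramanujan sum, $\E$ for an average over a finite set, and $\|\theta\|_{\mathbb T}$ for the distance from $\theta$ to $\Z$. The \emph{height} of $\theta$ at scale $W$ is
\[
h_W(\theta)=\min_{r\ge1}\max(r,\,W\|r\theta\|_{\mathbb T}).
\]
The Euclidean norm of a vector is $|\cdot|$. The operator and Hilbert--Schmidt norms of a matrix are $\|\cdot\|_\op$ and $\|\cdot\|_\HS$.

Our finitely supported functions $\phi:\Z\to\mathbb C$ each come with a \emph{length} $W$, a power of $q$, which fixes the normalizations
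\[
\widehat\phi(\theta)=\frac1W\sum_y\phi(y)e(y\theta),\qquad \|\phi\|^2=\frac1W\sum_y|\phi(y)|^2=W\int_0^1|\widehat\phi(\theta)|^2d\theta.
\]
If $\phi_1,\phi_2$ have lengths $W_1,W_2$, their concatenation
\[
(\phi_1\otimes\phi_2)(y)=\sum_{y_1+W_1y_2=y}\phi_1(y_1)\phi_2(y_2)
\]
has length $W_1W_2$ and Fourier transform $\widehat\phi_1(\theta)\widehat\phi_2(W_1\theta)$.

\section{Structure of the paper}
Section \ref{sec:Sieve} deduces Theorem \ref{thrm:Main} from Propositions \ref{prpstn:TypeI}, \ref{prpstn:Divisor} and \ref{prpstn:TypeII}. These are the subjects of Sections \ref{sec:TypeI}, \ref{sec:Divisor} and \ref{sec:TypeII} respectively. Three Fourier lemmas stated along the way are proved in Section \ref{sec:Fourier}. The Type II estimate rests on three bilinear bounds, which we prove in Section \ref{sec:Bilinear} using the matrix estimates of Section \ref{sec:Gram}.

\section{Basic estimates}
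We use the Siegel--Walfisz theorem and the large sieve (see \cite{IK}), the latter in the following form. Suppose that every interval of length $1/N$ in $\mathbb R/\Z$ contains at most $K$ of the points $\theta_i$. Then the matrix $(e(n\theta_i))$, with $n$ in an interval of length $N$, has squared operator norm $O(KN)$.

Let a planar lattice have covolume $D$ and shortest vector of length $\lambda$. A disc of radius $L$ about the origin contains $O(1+L/\lambda+L^2/D)$ lattice points, of which $O(1+L^2/D)$ are primitive. Applying this to the lattice $\{(m,W(m\theta-a)):m,a\in\Z\}$ and using the large sieve gives Vinogradov's bound: for $W=MR$,
\begin{equation}\label{eq:Vin}
\bigl\|(e(\theta mj))_{|m|\le qM,\,|j|\le R}\bigr\|_\op^2\ll W\Bigl(\frac1{h_W(\theta)}+\frac1M+\frac1R\Bigr).
\end{equation}

Landreau's inequality \cite{Lan} states that for $C,\eta>0$ we have
\begin{equation}\label{eq:Landreau}
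\tau(n)^C\ll_{C,\eta}\sum_{d\mid n,\ d\le n^\eta}\tau(d)^{O_{C,\eta}(1)}.
\end{equation}
Let $\mathcal P$ be a progression of $L$ integers of size $X^{O(1)}$ with common difference $Q$. At most $1+L(d,Q)/d$ of its terms are divisible by $d$, so
\begin{equation}\label{eq:DivAP}
\sum_{0\ne n\in\mathcal P}\tau(|n|)\ll_\eta(\tau(Q)\cL)^{O_\eta(1)}L+X^\eta.
\end{equation}
Next, let $Z\ge1$ and $H\le X^{O(1)}$, and suppose that $\varrho\ge0$ has mean at most $S$ and maximum $\ll Z^{O(1)}S$ on $[1,H]$. Then
\begin{equation}\label{eq:DivWeight}
\sum_{h\le H}\tau(h)\varrho(h)\ll Z^\epsilon\cL^{O(1)}HS.
\end{equation}
To see this, bound the terms with $\tau(h)>Z^\epsilon$ by using a large fixed moment of $\tau$.

Finally, Kim and Sarnak \cite{KS} showed that the non-zero Laplace spectrum of $\Gamma(Q)\backslash\mathbb H$ is at least $1/4-(7/64)^2$ for every $Q$. By the standard bound for spherical functions, averaging over hyperbolic balls of radius $\log T+O(1)$ therefore has norm
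\begin{equation}\label{eq:Gap}
O(T^{-25/64+\epsilon})
\end{equation}
on the functions of mean zero in $L^2(\Gamma(Q)\backslash\mathbb H)$, uniformly in $Q$.

\section{Sieve decomposition and proof of Theorem \ref{thrm:Main}}\label{sec:Sieve}
Fix $i_0\ge1$. A \emph{block} is the set of integers with exactly $k$ digits, all in $\cD$, whose $i_0$ leading digits are prescribed. Given a block, let $\cD_i$ be the set of digits allowed in position $i$, with $\cD_0$ restricted to the digits coprime to $q$. Put $\nu_i=(q/\#\cD)\mathbf 1_{\cD_i}$, so that
\begin{equation}\label{eq:Digit}
0\le\nu_i\le q^{\beta-\delta},\qquad \E_{0\le d<q}\,\nu_i(d)\le1.
\end{equation}
Let $\nu=\nu_0\otimes\dots\otimes\nu_{k-1}$, a function of length $X$.

Let $B$ be a large constant and $k_0=\lceil B\log\cL\rceil$. Define $\nu^\flat$ in the same way as $\nu$, but with $\nu_i$ replaced by the constant 1 on $\{0,\dots,q-1\}$ for $k_0\le i<k-k_0$. Its factors also satisfy \eqref{eq:Digit}. Both functions are supported on integers in $[X/q,X)$ coprime to $q$, and they have the same sum. We put
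\[
w=\nu-\nu^\flat.
\]
In the following propositions $A,C>0$ are arbitrary, and $B$ is sufficiently large in terms of them.

\begin{prpstn}[Type I estimate]\label{prpstn:TypeI}
We have
\[
\sum_{l\le X^{2/5}}\tau(l)^C\sup_\Phi\Bigl|\sum_nw(ln)\Phi\Bigl(\frac{ln}X\Bigr)\Bigr|\ll\frac X{\cL^A},
\]
where $\Phi$ runs over smooth functions on $[1/q,1]$ with $|\Phi|,|\Phi'|,|\Phi''|\le1$. Moreover,
\begin{equation}\label{eq:Moments}
\sum_n\tau(n)^C(\nu(n)+\nu^\flat(n))\ll X\cL^{O_C(1)}.
\end{equation}
\end{prpstn}

\begin{prpstn}[Divisor sums]\label{prpstn:Divisor}
We have
\[
\sum_{l\le X^{1/7}}\tau(l)\Bigl|\sum_n\tau(n)w(ln)\Bigr|\ll\frac X{\cL^A}.
\]
\end{prpstn}

\begin{prpstn}[Type II estimate]\label{prpstn:TypeII}
Let $\zeta=2/7$, or let $\zeta=1/3$ and $\#\cD>q^{8/9}$. If $|a_m|\le\tau(m)^C$ and $|b_n|\le\tau(n)^C$, then
\[
\sum_{X^{1/7}<m\le X^\zeta}\ \sum_na_mb_nw(mn)\ll\frac X{\cL^A}.
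\]
\end{prpstn}

\begin{proof}[Proof of Theorem \ref{thrm:Main} assuming Propositions \ref{prpstn:TypeI}--\ref{prpstn:TypeII}]
Let $\rho$ be the indicator function of the integers with no prime factor $p\le X^\zeta$, and put $\tau_1=1$, $\tau_2=\tau$. Comparing Euler products gives, for $j=1,2$,
\[
\rho(n)\tau_j(n)=\sum_{\mathcal S:\ l(\mathcal S)\mid n}(-1)^{\#\mathcal S}\tau_j(n/l(\mathcal S)).
\]
Here $\mathcal S$ runs over sets of pairs $(p,c)$ with $p\le X^\zeta$ and $1\le c\le j$, and $l(\mathcal S)=\prod_{(p,c)\in\mathcal S}p$. Each $l$ arises from at most $\tau(l)$ sets. We sum this identity against $w(n)$. Propositions \ref{prpstn:TypeI} and \ref{prpstn:Divisor} handle the terms with $l(\mathcal S)\le X^{1/7}$.

For the other terms, give $(p,c)$ the label $2p+c$ and list $\mathcal S$ in decreasing order of label. Let $\mathcal S_1$ be the shortest initial segment with $l(\mathcal S_1)>X^{1/7}$, and let $\mathcal S_2$ be the rest. Either $\mathcal S_1$ has one element or all its primes are at most $X^{1/7}$. In both cases $l(\mathcal S_1)\le X^\zeta$. The only condition linking the two sets is $u>v$, where $u$ is the least label in $\mathcal S_1$ and $v$ is the greatest in $\mathcal S_2$ (or 0). For integers $0\le u,v\le X$ we have
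\[
\mathbf 1_{u>v}=\int_0^1e(t(u-v))\sum_{1\le h\le X}e(-ht)\,dt,
\]
and the sum over $h$ has $L^1$ norm $O(\cL)$. Thus Proposition \ref{prpstn:TypeII} applies with $m=l(\mathcal S_1)$, and we obtain
\begin{equation}\label{eq:Rough}
\sum_nw(n)\rho(n)\ll X\cL^{-2},\qquad\sum_nw(n)\rho(n)\tau(n)\ll X\cL^{-2}.
\end{equation}

Let $N_j$ be the sum of $\nu\rho$ over products of $j$ distinct primes, and define $N_j^\flat$ similarly. Only $j\le3$ occur. Integers which are not squarefree contribute $O(X^{1-\zeta+1/7})$ to \eqref{eq:Rough}. Taking the combinations $2-\tau/2$ and $4/3-\tau/6$ gives
\[
N_1-2N_3=N_1^\flat-2N_3^\flat+O(X\cL^{-2}),\qquad N_1+\tfrac23N_2=N_1^\flat+\tfrac23N_2^\flat+O(X\cL^{-2}).
\]
The value $\nu^\flat(n)$ depends only on $n \bmod q^{k_0}$ and $\lfloor nq^{k_0}/X\rfloor$, and $q^{k_0}=\cL^{O(B)}$. Applying the Siegel--Walfisz theorem to the largest prime factor gives
\[
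N_j^\flat=(I_j+o(1))\frac{q}{\varphi(q)\cL}\sum_n\nu(n),
\]
where
\[
I_1=1,\qquad I_2=\log\frac{1-\zeta}{\zeta},\qquad I_3=\frac16\iint_{u,\,v,\,1-u-v\ge\zeta}\frac{du\,dv}{uv(1-u-v)}.
\]
For $\zeta=2/7$ the region has area $1/98$ and the integrand is at most $343/12$, so $I_3\le7/144$. Since $N_2,N_3\ge0$, the number of primes in the block, divided by $\kappa_\cD/\cL$ times the size of the block, lies between $65/72+o(1)$ and $1+\frac23\log\frac52+o(1)$. Both constants lie strictly between $9/10$ and $5/3$. For $\zeta=1/3$ we have $N_3=N_3^\flat=0$, and the ratio is $1+o(1)$.

Finally, let $x$ have $k$ digits. Elements of $\cA(x)$ with fewer than $k-\sqrt k$ digits number $o(\#\cA(x)/\log x)$. The others form a union of blocks together with part of one further block, whose size is $O((\#\cD)^{-i_0}\#\cA(x))$. We sum the bounds above, let $x\to\infty$, and then let $i_0\to\infty$.
\end{proof}

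\section{Type I estimate}\label{sec:TypeI}
Let $U,W$ be powers of $q$ with $UW\le X$. We write $\nu_{U,W}$ for the concatenation of the $\nu_i$ with $U\le q^i<UW$, a function of length $W$. The bounds we prove for $\nu$ and $\nu_{U,W}$ use only \eqref{eq:Digit} and the support of $\nu$, so they apply equally to $\nu^\flat$.

The argument of this section is standard (compare \cite{DM,May}). It needs two lemmas, which are proved in Section \ref{sec:Fourier}.

\begin{lmm}[$\ell^2$ bound]\label{lmm:L2}
If $\Theta\subset\mathbb R/\Z$ has $O(1)$ points in each interval of length $1/H$, then
\[
\sum_{\theta\in\Theta}|\widehat\nu_{U,W}(\theta)|^2\ll H^\beta+HW^{\beta-1}.
\]
\end{lmm}

\begin{lmm}[Small heights]\label{lmm:Small}
If $h_X(\theta)\le\cL^A$ and $B\ge4A$, then $\widehat w(\theta)\ll\cL^{-A}$.
\end{lmm}

\begin{proof}[Proof of Proposition \ref{prpstn:TypeI} assuming Lemmas \ref{lmm:L2} and \ref{lmm:Small}]
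On $[1/q,1]$ we may write $\Phi(u)=\int\widetilde\Phi(t)e(tu)dt$ with $\widetilde\Phi(t)\ll(1+|t|)^{-2}$. Only $l$ coprime to $q$ contribute. Detecting divisibility by $l$ with additive characters bounds our sum by
\[
X\cL^{O_C(1)}\int_{\mathbb R}\ \sum_{\substack{r\le X^{2/5}\\(r,q)=1}}\frac{\tau(r)^C}{r}\sum_{\substack{a\bmod r\\(a,r)=1}}\Bigl|\widehat w\Bigl(\frac ar+\frac tX\Bigr)\Bigr|\frac{dt}{(1+|t|)^2}.
\]
Split each of $\nu$ and $\nu^\flat$ into two factors of length $\asymp X^{1/2}$. Multiplication by $q$ permutes the fractions $a/r$. By Cauchy--Schwarz and Lemma \ref{lmm:L2}, the terms with $r\asymp H$ therefore contribute
\[
\ll H^{\epsilon-1}(H^{2/7}+H^2X^{-3/7})\ll H^{-1/15}
\]
to the double sum, uniformly in $t$. Hence we may restrict to $r,|t|\le\cL^{A'}$ for a suitable $A'=A'(A,C)$, and then Lemma \ref{lmm:Small} gives the first claim. Omitting this last step shows that $\sum_{l\le X^{2/5}}\tau(l)^C\sum_n(\nu+\nu^\flat)(ln)\ll X\cL^{O_C(1)}$. With \eqref{eq:Landreau} this gives \eqref{eq:Moments}.
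\end{proof}

\section{Divisor sums}\label{sec:Divisor}
Fix a smooth compactly supported function $\omega_0$ such that $\Phi_0(u)=\int\omega_0(t)e(tu)dt$ is real and at least 1 on $[0,2]$. In this section $\omega$ denotes a smooth function supported on $[1/2,2]$ with $\omega,\omega',\omega''\ll1$.

\begin{lmm}[Farey fractions in residue classes]\label{lmm:Farey}
Let $Q$ be a power of $q$, and let $2\le T\le H^2\ll QT$. Define $\Psi(\xi)\in\mathbb C^{\Z/Q\Z}$ by
\[
\Psi_b(\xi)=\sum_{\substack{(r,s)=1,\ r>0\\ s\equiv br\bmod Q}}\omega\Bigl(\frac rH\Bigr)\omega_0\Bigl(T\Bigl(\xi+\frac sr\Bigr)\Bigr).
\]
Let $\Pi$ be an orthogonal projection of rank at most $l$, whose image lies in the span of the characters $b\mapsto e(by/Q)$ with $(y,q)=1$. Then
\[
\int_0^1|\Pi\Psi(\xi)|^2d\xi\ll\frac{H^2}{T}\Bigl(\frac lQ+l^{1/2}T^{-25/64+\epsilon}\Bigr).
\]
\end{lmm}

\begin{proof}[Proof of Proposition \ref{prpstn:Divisor} assuming Lemma \ref{lmm:Farey}]
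Choose a smooth function $V$ on $(0,\infty)$ which vanishes on $[2,\infty)$ and satisfies $V(u)+V(1/u)=1$. We have $\mathbf 1_{d\mid y}=d^{-1}\sum_{r\mid d}c_r(y)$, so for $(y,q)=1$
\[
\tau(y)=2\sum_{d\mid y}V\Bigl(\frac d{\sqrt y}\Bigr)=\sum_{(r,q)=1}\frac{c_r(y)}rV_1\Bigl(\frac r{\sqrt y}\Bigr),\qquad V_1(u)=2\sum_{(n,q)=1}\frac{V(nu)}n.
\]
In the relevant range $u^jV_1^{(j)}(u)\ll_j\cL$. We split $r$ smoothly into dyadic ranges $r\asymp H$. If $H\le X^{1/7}$, we expand $c_r(y)=\sum_{d\mid(r,y)}d\mu(r/d)$ and apply Proposition \ref{prpstn:TypeI} with modulus $ld\ll X^{2/7}$.

For $H>X^{1/7}$ we bound the contributions of $\nu$ and $\nu^\flat$ separately, by the same argument. Fix $l\le X^{1/7}$ and a power $Q\asymp X^{2/7}$ of $q$. Put $Y=X/l$ and $T=Y/Q\gg X^{4/7}$, so that $Q\ll H^2\ll QT$. We expand the smooth weight in a Fourier series in $y/2Y$, first dividing it by $\Phi_0(y/Y)$ if $H^2\ge T$. At the cost of a factor $O(\cL)$, this leaves sums
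\[
\mathcal T=\frac1H\sum_{(r,q)=1}\omega\Bigl(\frac rH\Bigr)\sum_yc_r(y)G(y)\Phi_0\Bigl(\frac yY\Bigr),\qquad G(y)=\nu(ly)e(\eta y),
\]
where $\eta$ is real and the factor $\Phi_0$ is omitted if $H^2<T$. We claim that
\begin{equation}\label{eq:TClaim}
|\mathcal T|^2\ll X^{-1/7}Y|G|^2,\qquad\text{where }|G|^2=\sum_y\nu(ly)^2.
\end{equation}
The divisor bound gives $\sum_l|G|^2\ll X^{8/7-\delta+\epsilon}$. By Cauchy--Schwarz in $l$, the claim then gives a total contribution $O(X^{1-\delta/2+\epsilon})$, which suffices.

Write $y=y_0+Qy_1$ with $0\le y_0<Q$. The carry $c=\lfloor ly_0/Q\rfloor$ takes at most $l$ values, and $\nu(ly)=\nu_{1,Q}(ly_0-Qc)\nu_{Q,X/Q}(ly_1+c)$. Hence
\begin{equation}\label{eq:Rank}
G(y)=\sum_{0\le c<l}G_c(y_0)G_c'(y_1),\qquad\sum_c|G_c|^2|G_c'|^2=|G|^2,
\end{equation}
where the $G_c$ have disjoint supports consisting of integers coprime to $q$. If $H^2<T$, the large sieve in $y_0$ and in $y_1$ gives
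\[
|\mathcal T|\ll H^{-1}(Q+H^2)^{1/2}(T+H^2)^{1/2}\sum_c|G_c||G_c'|\ll(lT)^{1/2}|G|,
\]
which proves \eqref{eq:TClaim} in this case.

If $H^2\ge T$, we use $\Phi_0(y/Y)e(ay/r)=Y\int\omega_0(Y(\theta-a/r))e(\theta y)d\theta$. We reduce $\theta$ modulo 1, and substitute $\theta=(b+\xi)/Q$ and $s=br-aQ$. The conditions on $r,s$ in $\Psi_b$ force $(r,q)=1$, so we obtain
\[
\mathcal T=\frac TH\int_0^1\sum_{b\bmod Q}\Psi_b(\xi)\sum_yG(y)e\Bigl(\frac{by_0}Q+\xi y_1\Bigr)e\Bigl(\frac{\xi y_0}Q\Bigr)d\xi.
\]
Expand the last factor in its Taylor series. The $j$th term is $(2\pi i\xi)^j/j!$ times the pairing of $\Psi(\xi)$ with the vector
\[
\Bigl(\sum_y(y_0/Q)^jG(y)e(by_0/Q+\xi y_1)\Bigr)_{b\bmod Q}.
\]
By \eqref{eq:Rank}, the conjugate of this vector lies in a space of the kind allowed in Lemma \ref{lmm:Farey}, independent of $\xi$. By Parseval, its squared norm has integral at most $Q|G|^2$. Therefore
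\[
|\mathcal T|^2\ll Y|G|^2\Bigl(\frac lQ+l^{1/2}T^{-25/64+\epsilon}\Bigr)\ll Y|G|^2\bigl(X^{-1/7}+X^{-17/112+\epsilon}\bigr).
\]
Since $17/112>1/7$, this proves \eqref{eq:TClaim}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lmm:Farey}]
Put $L=HT^{-1/2}$, so that $1\le L^2\ll Q$, and let $\Phi(u_1,u_2)=\omega(u_1)\omega_0(u_2/u_1)$. We embed $\Z/Q\Z$ in $\mathbb P=\mathbb P^1(\Z/Q\Z)$ by $b\mapsto[1:b]$, and extend $\Pi$ by zero. For $g\in SL_2(\mathbb R)$ define
\[
\psi(g)=\sum_{v\in\Z^2\text{ primitive}}\Phi(vg/L)\mathbf 1_{[v]}\in\mathbb C^{\mathbb P},
\]
where $v$ is a row vector. Then $\psi(\gamma g)=\pi(\gamma)\psi(g)$ for $\gamma\in SL_2(\Z)$, where $\pi$ is the permutation representation on $\mathbb P$. Moreover,
\[
\Pi\Psi(\xi)=\Pi\psi(g_\xi),\qquad g_\xi=\begin{pmatrix}1&\xi\\0&1\end{pmatrix}\begin{pmatrix}T^{-1/2}&0\\0&T^{1/2}\end{pmatrix},\qquad g_\xi i=\xi+\frac iT.
\]
There are $O(L^2)$ non-zero terms in $\psi(g)$. Those with a given $[v]$ are primitive vectors of a sublattice of index $Q$, so there are $O(1+L^2/Q)=O(1)$ of them. Thus $|\psi(g)|^2\ll L^2$ uniformly in $g$.

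Let $D$ run over a basis of the left-invariant differential operators of order at most 2. Applying $D$ replaces $\Phi$ by another bounded function of bounded support, so also $|D\psi(g)|^2\ll L^2$. Define a positive semidefinite matrix-valued function on $\mathbb H$ by
\[
F(gi)=\sum_D\int_{SO(2)}D\psi(g\kappa)\,D\psi(g\kappa)^*\,d\kappa.
\]
It satisfies $F(\gamma z)=\pi(\gamma)F(z)\pi(\gamma)^{-1}$ and $\|F\|_\HS\le\tr F\ll L^2$.

By the Sobolev inequality in dimension three, $|\Pi\psi(g_\xi)|^2$ is at most a constant times the integral of $\tr(\Pi F)$ over the unit ball about $\xi+i/T$. A point of $\mathbb H$ lies in this ball for a set of $\xi$ of measure $O(1/T)$. For $\xi\in[0,1]$, all these balls lie within distance $\log T+O(1)$ of $i$. A ball of that radius has area $\asymp T$. By positivity, therefore,
\begin{equation}\label{eq:Ball}
\int_0^1|\Pi\Psi(\xi)|^2d\xi\ll\tr(\Pi\,\mathcal MF(z_0))
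\end{equation}
for every $z_0$ within distance 1 of $i$, where $\mathcal M$ averages over balls of a suitable radius $\log T+O(1)$.

Write $F=F_0+F_1$, where $F_0$ is the mean of $F$ on $\Gamma(Q)\backslash\mathbb H$. Applying \eqref{eq:Gap} to each entry, we see that $\|\mathcal MF_1\|_\HS$ has root mean square $O(L^2T^{-25/64+\epsilon})$. This function is invariant under all of $SL_2(\Z)$, so it satisfies the same bound at some permitted point $z_0$. Since $\|\Pi\|_\HS\le l^{1/2}$, the contribution of $F_1$ to \eqref{eq:Ball} is acceptable.

The matrix $F_0$ is positive semidefinite and commutes with $\pi(SL_2(\Z/Q\Z))$. In particular it commutes with the maps $b\mapsto u^2b+c$ for units $u$. Its compression to $\Z/Q\Z$ is therefore diagonal in the characters $e(by/Q)$, and the eigenvalues at $y$ and $u^2y$ agree. There are $\gg_qQ$ squares of units, so the eigenvalues with $(y,q)=1$ are $O(L^2/Q)$. Hence $\tr(\Pi F_0)\ll lL^2/Q$.
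\end{proof}

\section{Type II estimate}\label{sec:TypeII}
By \eqref{eq:Moments} we may discard the terms of Proposition \ref{prpstn:TypeII} in which $\tau(m)$ or $\tau(n)$ exceeds a large power of $\cL$. After increasing $A$, we may thus assume that $|a_m|,|b_n|\le1$. Let $M$ be a power of $q$ with $X^{1/7}\ll M\le X^\zeta$. We write $m\sim M$ to mean $M<m\le qM$ and $(m,q)=1$, and we put $b_0=0$ and
\[
\Sigma(f)=\frac1X\sum_{m\sim M}\ \sum_{0\le n<X/M}a_mb_nf(mn).
\]
We must show that $\Sigma(w)\ll\cL^{-A}$.

A \emph{window function} is a function $\phi$ of length $W$, supported on $|y|\ll\cL^3W$, such that $|\widehat\phi|\le|\widehat\nu_{U,W}|$ for some $U$. In particular, $\|\phi\|^2\le W^\beta$. We say its \emph{spectrum} lies in a set if $\widehat\phi\ll X^{-100}$ outside that set. We call $\phi$ \emph{$P$-minor} if its spectrum lies in $\{h_W\ge P\}$. Functions with $\|\phi\|<X^{-20}$ make a trivially acceptable contribution below. We discard them, and omit the errors arising from frequencies outside the spectrum.

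\begin{lmm}[Mass of the major arcs]\label{lmm:Mass}
For $P\ge1$ we have
\[
W\int_{h_W(\theta)\le P}|\widehat\nu_{U,W}(\theta)|^2d\theta\ll P^{2\beta}.
\]
\end{lmm}

We will decompose $\nu$ into functions of the forms
\begin{align}
f&=\nu_{1,U}\otimes\phi\otimes\nu_{X/U',U'},\label{eq:One}\\
f&=\nu_{1,U}\otimes\phi\otimes\phi'\otimes\nu_{X/U',U'},\label{eq:Two}
\end{align}
each of length $X$. Here $\phi,\phi'$ are window functions of lengths $W=MR$ and $W'=MR'$, with $R,R'\ge1$. Put $Z=UU'$. We always assume that
\begin{equation}\label{eq:Standing}
U,U'\ll M^{1/(1-\beta)},
\end{equation}
and that the spectrum of each window function lies in a set of measure $\ll Z^{O(1)}$ divided by its length. By Cauchy--Schwarz this implies
\begin{equation}\label{eq:Sup}
\max|\phi|\ll Z^{O(1)}\|\phi\|.
\end{equation}
From now on $F\lessapprox G$ means $F\ll Z^{O(\epsilon)}\cL^{O(1)}G$. The constant in $O(\epsilon)$ is absolute, and the power of $\cL$ is independent of $A$ and $B$.

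The next three propositions hold provided $a_m$ vanishes on a certain set $\mathcal E$ of $O(MX^{-\epsilon/2})$ integers, which depends only on $\nu$ and $M$.

\begin{prpstn}[One window]\label{prpstn:One}
Let $f$ be as in \eqref{eq:One} with $U=U'$ and $Z\ge M$. Let $\phi$ be $P$-minor, and put $S=Z^\beta\|\phi\|^2$. Then
\[
|\Sigma(f)|^2\lessapprox Z^{-\delta/2}\Bigl(\frac S{\min(M,R)}+Z^\beta P^{2\beta-1}+S\Bigl(\frac MZ\Bigr)^{1/2}\Bigr).
\]
\end{prpstn}

\begin{prpstn}[One window with small spectrum]\label{prpstn:Sparse}
Let $f$ be as in \eqref{eq:One} with $U=U'\le M$, and put $S=Z^\beta\|\phi\|^2$. Suppose the spectrum of $\phi$ lies in $\{h_W\asymp P\}$, where $P\le\min(M,Z)$ and $P^2\le X^{-1/30}R$. Then
\[
|\Sigma(f)|^2\lessapprox Z^{-\delta}S(P^{-1}+Z^{-1/4}).
\]
\end{prpstn}

\begin{prpstn}[Two windows]\label{prpstn:Two}
Let $f$ be as in \eqref{eq:Two} with $M,R\gg X^\beta$. Let $\phi$ be $P$-minor and let $\phi'$ be $P'$-minor. Put
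\[
\cC_0=U^{3\beta-1}\|\phi\|^4,\qquad\cC=\cC_0+U^{3\beta}P^{4\beta-1},
\]
and define $\cC'$ in the same way as $\cC$ from $U',\phi',P'$.
\begin{enumerate}
\item If $R'\gg X^\beta$, then $|\Sigma(f)|^2\lessapprox Z^{-\delta}\bigl(1+(\cC\cC')^{1/2}\bigr)$.
\item If $R'\gg U'$, then $|\Sigma(f)|^2\lessapprox Z^{-\delta}\bigl(1+(X/W)^\beta P^{2\beta-1}+(\cC_0\cC')^{1/2}\bigr)$.
\end{enumerate}
\end{prpstn}

\begin{proof}[Proof of Proposition \ref{prpstn:TypeII} assuming Lemma \ref{lmm:Mass} and Propositions \ref{prpstn:One}--\ref{prpstn:Two}]
We have $|w|\le w+2\nu^\flat$ and $\nu^\flat\le\cL^{O(B)}$. By Proposition \ref{prpstn:TypeI} we may therefore assume that $a_m$ vanishes on the sets $\mathcal E$ for both $\nu$ and $\nu^\flat$.

\emph{Splitting a window.} Given $W$ and $P\ge1$, convolve the indicator function of the $1/W$-neighbourhood of $\{h_W\le P\}$ with the probability density proportional to
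\[
(\sin\pi W\theta/\sin\pi\theta)^{2\lceil100\cL\rceil}.
\]
This density has mass $O(X^{-130})$ on $\|\theta\|_{\mathbb T}\ge1/W$. The result is a trigonometric polynomial $0\le\chi\le1$ of degree $O(\cL W)$. Multiplying $\widehat\phi$ by $\chi$ and by $1-\chi$ gives $\phi=\phi^{\rm maj}+\phi^{\rm min}$, where $\phi^{\rm min}$ is $P$-minor and $\phi^{\rm maj}$ has spectrum in $\{h_W\le3P\}$.

To \emph{sweep} a window, we split it and set $\phi^{\rm min}$ aside as a piece. We then concatenate $\phi^{\rm maj}$ with the adjacent digit weight on one or both sides, which divides the corresponding $U$ or $U'$ by $q$, and repeat. We stop when these outer lengths reach 1, and keep the final major part as a last piece. The parameter $P$ will be a fixed power of the outer length. There are $O(\cL)$ steps, so all pieces are window functions. Adding one digit multiplies the bound for the height of the spectrum by at most $q$. Hence, by Lemma \ref{lmm:Mass}, every piece except the first satisfies
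\begin{equation}\label{eq:Later}
\text{the spectrum of $\phi$ lies in }\{h_W\asymp P\},\qquad\|\phi\|^2\ll P^{2\beta}.
\end{equation}

We will write $\nu$ as a sum of $O(\cL^2)$ functions $f$ of the forms \eqref{eq:One} and \eqref{eq:Two}, each satisfying
\begin{equation}\label{eq:Goal}
|\Sigma(f)|^2\lessapprox Z^{-\delta/2}.
\end{equation}
The assumption on the measure of the spectrum follows from \eqref{eq:Later}, except for first pieces, where it is trivial because $Z\gg X^{1/12}$. Write $M=X^\mu$. All lengths below are rounded to powers of $q$.

First we record a bound for $\beta=1/7$. Suppose we sweep a bottom or top part of $\nu$ of length $Q$ towards its outer end, starting from the outer length $U_0$ and taking $P=U$. Since $U^{7\beta-1}=1$, every piece has
\begin{equation}\label{eq:Half}
\cC\ll1+Q^{2/7}U_0^{-6/7}.
\end{equation}

\emph{Case 1: $\mu\le4/21$.} Cut $\nu$ at $X^{1/2}$ and sweep both halves in this way from $U_0=X^{1/6}$. Then \eqref{eq:Standing} holds, $R,R'\gg X^{1/3-\mu}\ge X^{1/7}$, and $\cC,\cC'\ll1$ by \eqref{eq:Half}. Proposition \ref{prpstn:Two}(1) gives \eqref{eq:Goal} for every pair of pieces.

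\emph{Case 2: $4/21\le\mu\le3/14$.} Put
\[
U=M^{7/6},\qquad U_0'=X^{1/3}/U,\qquad Q'=MU_0'^2,\qquad W=\frac X{UQ'}=X^{1/3+\mu/6}.
\]
Then $R=X^{1/3-5\mu/6}\ge X^{1/7}$. Split $\nu_{U,W}$ once, with
\[
P=(X/W)^{1/5}=X^{2/15-\mu/30}\le M^{2/3}.
\]
In the term containing $\phi^{\rm min}$, sweep the top part of length $Q'$ from $U_0'$. Throughout this sweep $R'\gg U'$. We have $(X/W)^\beta P^{2\beta-1}=1$, and
\[
\cC_0\ll\frac{(X/Q')^{2/7}}M=X^{(2-13\mu)/21}\le1,\qquad\cC'\ll1+\frac M{(X/Q')^{2/7}},
\]
the latter by \eqref{eq:Half}. So Proposition \ref{prpstn:Two}(2) gives \eqref{eq:Goal} for these pieces.

Since $Q'\ge U$, the term containing $\phi^{\rm maj}$ has the form \eqref{eq:One} with $U=U'=M^{7/6}$. For this term Lemma \ref{lmm:Mass} gives $S\lessapprox(UQ')^\beta P^{2\beta}\ll M^{2/3}$, and its value of $R$ is $X^{1-10\mu/3}$. Thus it satisfies
\begin{equation}\label{eq:Start}
U=U',\qquad Z\ge M,\qquad S\lessapprox(Z/M)^{1/2},\qquad R\gg X^\beta.
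\end{equation}

\emph{Case 3: $3/14\le\mu\le2/7$ with $\beta=1/7$, or $2/7\le\mu\le1/3$ with $\beta=1/9$.} We view $\nu$ itself in the form \eqref{eq:One}, with $U=U'=M^{1/2}X^\beta$. The lower bound on $\mu$ gives \eqref{eq:Standing}. The upper bound gives $R=X^{1-2\mu-2\beta}\ge X^\beta$. Since $S\le X^\beta$, we again have \eqref{eq:Start}.

To finish Cases 2 and 3, we sweep the function satisfying \eqref{eq:Start} on both sides at once, with $P=Z^{\beta/(1-2\beta)}$. Then $Z^\beta P^{2\beta-1}=1$, and always $S\le X^\beta\ll\min(M,R)$. Proposition \ref{prpstn:One} gives \eqref{eq:Goal} for the first piece. The later pieces have $S\ll P$ by \eqref{eq:Later}, so the same proposition applies to them as long as $Z\ge MP^2$.

Suppose that $Z<MP^2$. For $\beta=1/7$ we have $Z=P^5$, so $P^3<M$ and $R/P^2\ge X/M^{10/3}\ge X^{1/21}$. For $\beta=1/9$ we have $Z=P^7$, so $P^5<M$ and $R/P^2\ge X/M^{14/5}\ge X^{1/15}$. In both cases $U\le M$ and $P\le Z^{1/4}$, and Proposition \ref{prpstn:Sparse} gives \eqref{eq:Goal}.

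\emph{Conclusion.} Each piece has $\widehat f=\chi_f\widehat\nu$, where $|\chi_f|\le1$ and $\chi_f$ does not depend on the digit weights. The same multipliers decompose $\nu^\flat$ into pieces $f^\flat$. By \eqref{eq:Goal}, the pieces with $Z>\cL^{A'}$ contribute $O(\cL^{-A})$ for a suitable $A'$ independent of $B$.

If $Z\le\cL^{A'}$, then $\chi_f\ll X^{-100}$ outside a set of measure $O(Z^3/X)$. For \eqref{eq:One} this follows from $h_W(U\theta)\ll P\le Z$. For \eqref{eq:Two}, the condition $h_W(U\theta)\ll U$ confines $\theta$ to $O(U^3)$ intervals of length $1/(UW)$. On each of these, $h_{W'}(UW\theta)\ll U'$ holds on a proportion $O(U'^2/W')$. Fourier inversion and \eqref{eq:Vin} now give
\[
\Sigma(f-f^\flat)\ll\cL^{3A'}\sup_\theta|\widehat w(\theta)|\bigl(h_X(\theta)^{-1/2}+M^{-1/2}\bigr)+X^{-1}.
\]
By Lemma \ref{lmm:Small} this is $O(\cL^{-A-2})$ once $B$ is sufficiently large.
\end{proof}

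\section{Fourier estimates}\label{sec:Fourier}
By \eqref{eq:Digit}, each digit contributes a factor of modulus at most 1 to $\widehat\nu_{U,W}$. We may therefore drop any of these factors in an upper bound.

\begin{proof}[Proof of Lemma \ref{lmm:L2}]
Keep only the lowest digits, forming a function of length $W_1\asymp\min(H,W)$. Since $\|\nu_{U,W_1}\|^2\le W_1^\beta$, the large sieve gives the bound $O(HW_1^{\beta-1})$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lmm:Mass}]
We consider the arcs $|\theta-a/r|\le P/(rW)$ with $(a,r)=1$ and $r\asymp H\le P$, and show that they contribute $O((HP)^\beta)$. Summing over dyadic $H$ then gives the result.

If $W\ll HP$ this follows from Parseval. Otherwise, choose powers $W_1\asymp H^2$ and $W_2\asymp P/H$ of $q$ with $W_1W_2\le W$. We have
\[
|\widehat\nu_{U,W}(\theta)|\le|\widehat\nu_{U,W_1}(\theta)|\,|\widehat\nu_{UW/W_2,W_2}(W\theta/W_2)|.
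\]
Each arc covers $O(1)$ periods of the second factor. By Parseval, $W$ times the integral of its square over the arc is $O(W_2^\beta)$. The arcs have length $O(H^{-2})$, so by Lemma \ref{lmm:L2} the maxima of the square of the first factor on the arcs have sum $O(H^{2\beta})$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lmm:Small}]
Write $\theta=a/r+\eta$ with $(a,r)=1$, $r\le\cL^A$ and $|\eta|\le\cL^A/X$. It suffices to compare the factors of $\widehat\nu$ and $\widehat\nu^\flat$ coming from the positions $k_0\le i<k-k_0$. Note that $2^{k_0}\ge\cL^{2A}$.

If every prime factor of $r$ divides $q$, then $r\mid q^{k_0}$ and both factors are $1+O(\cL^Aq^{-k_0})$. Otherwise $\|q^i\theta\|_{\mathbb T}\ge1/(2r)$ for all $i\le k/2$. Multiplication by $q$ multiplies this distance by $q$ as long as it is below $1/(2q)$. So there are $\gg_A\cL/\log\cL$ positions $i\in[k_0,k/2]$ with $\|q^i\theta\|_{\mathbb T}\ge1/(2q)$. Since the differences of $\cD$ have greatest common divisor 1, each such position contributes a factor of modulus at most $1-c$ for some $c=c(q)>0$. The same holds for the full digit set. Both transforms are then smaller than any power of $1/\cL$.
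\end{proof}

\section{Gram matrix estimates}\label{sec:Gram}
Let $\phi$ be a window function of length $W=MR$ satisfying \eqref{eq:Sup}. Let $M_1,M_2\le M$ be powers of $q$ with $\min(M_1,M_2)\le Z$. We average over the points
\[
\xi=\frac s{M_1}+Rs',\qquad0\le s<M_1,\quad0\le s'<M_2.
\]
Put $J=\cL^5R$, and let $\phi_{m,z}$ be the row vector $(\phi(z+mj))_{|j|\le J}$. Let $\cB_\xi$ be the matrix with rows $W^{-1/2}\phi_{m,z}$, indexed by triples of integers $(m,\sigma,c)$, where
\[
m\sim M,\qquad|\sigma|\le\cL^4,\qquad z=\lfloor m\xi\rfloor+\sigma+cW.
\]
Each $m$ gives $\cL^{O(1)}$ non-zero rows. The Gram matrix $\Gamma_\xi=\cB_\xi^*\cB_\xi$ has entries
\[
\Gamma_\xi(j,j+t)=\frac1W\sum_{m\sim M}g_{mt}(\lfloor m(\xi+j)\rfloor),
\]
where $g_h$ is the function of period $W$ given by
\[
g_h(z)=\sum_{\sigma,c}\overline{\phi(z+\sigma+cW)}\phi(z+\sigma+cW+h).
\]
Let $\Gamma^0$ be the matrix obtained on replacing each $g_h$ by its mean. It does not depend on $\xi$. Let $E_\xi$ be the off-diagonal part of $\Gamma_\xi-\Gamma^0$.

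\begin{lmm}[Variance bound]\label{lmm:Variance}
We have
\[
\E_\xi\|E_\xi\|_\HS^2\lessapprox\frac M{M_1M_2}\|\phi\|^4.
\]
Suppose in addition that $M_1=M_2=U$, that $P\le Z$ and $P=o(R)$, and that the spectrum of $\phi$ lies in $\{\|r\theta\|_{\mathbb T}\ll P/W\}$ for a single $r\ll P$. Then
\[
\E_\xi\|\Gamma_\xi-\Gamma^0\|_\HS^2\lessapprox\|\phi\|^4/U.
\]
\end{lmm}

\begin{proof}
Let $\varrho(h)$ be the mean of $|g_h|^2$, so that $\varrho(h)\lessapprox W^{-1}\sum_y|\phi(y)\phi(y+h)|^2$. The right hand side has sum $W\|\phi\|^4$ over $h$. By \eqref{eq:Sup} and \eqref{eq:DivWeight},
\begin{equation}\label{eq:gSum}
\sum_{m\sim M}\ \sum_{0<|t|\le2J}\varrho(mt)\lessapprox W\|\phi\|^4.
\end{equation}

Put $n=M_1(\xi+j)$ and $N=M_1M_2R$. As $\xi$ and $j$ vary, the integer $n$ satisfies $|n|\lessapprox N$ and takes each value $\lessapprox1$ times. Expanding $x\mapsto g_{mt}(\lfloor x/M_1\rfloor)$ in characters modulo $M_1W$ gives
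\[
(\Gamma_\xi-\Gamma^0)(j,j+t)=\frac1W\sum_{m\sim M}\ \sum_{0<|\ell|\le M_1W/2}\gamma_t(m,\ell)e\Bigl(\frac{\ell mn}{M_1W}\Bigr).
\]
Here $\gamma_t(m,\ell)$ is the Fourier coefficient of $g_{mt}$ at $\ell\bmod W$, multiplied by a factor $O(\min(1,W/|\ell|))$. We split the frequencies into the range $|\ell|\le W$, where we put $K=1$, and dyadic ranges $|\ell|\asymp KW$. In each range $\sum_\ell|\gamma_t(m,\ell)|^2\ll\varrho(mt)/K$.

Suppose that, in each range, $\lessapprox K\mathfrak m$ pairs $(\ell,m)$ have $\ell m$ in any given interval of length $M/M_2$ modulo $M_1W$. Since $M/M_2=M_1W/N$, the large sieve gives
\[
\E_\xi\sum_j|(\Gamma_\xi-\Gamma^0)(j,j+t)|^2\lessapprox\frac{N\mathfrak m}{M_1M_2W^2}\sum_{m\sim M}\varrho(mt).
\]
By \eqref{eq:gSum}, the sum over $t\ne0$ is $\lessapprox\mathfrak m\|\phi\|^4/M$.

The non-zero products $\ell m$ to be counted lie in a two-dimensional progression, with steps $1$ and $M_1W$ and side lengths $O(M/M_2)$ and $O(KM/M_1)$. The longer side has length $L\gg M/Z$, so $X^{\epsilon/7}\ll LZ^\epsilon$. Applying \eqref{eq:DivAP} along that side shows that we may take $\mathfrak m=M^2/(M_1M_2)$. This proves the first claim.

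Under the additional hypotheses $\max|\phi|^2\ll P\|\phi\|^2$, so $t=0$ may be included in \eqref{eq:gSum}. Also $\ell/W$ must be a difference of two points of the spectrum. So we need only count those $\ell$ with $r\ell=aW+O(P)$ for an integer $a\ll Kr$. Since $PM=o(W)$, the condition on $\ell m$ confines $am$ to $O(1)$ classes modulo $rU$.

By \eqref{eq:DivAP}, there are $\lessapprox KM/U$ pairs $(a,m)$ with $a\ne0$. Given $a$ and $m$, the possible products $\ell m$ differ by $O(PM)=o(W)$, and hence by at most $M/U<m$. Thus $\ell$ is determined. If $a=0$ then $\ell m=o(W)$, so $\ell m$ lies in a single interval of length $M/U$, and \eqref{eq:DivAP} gives $\lessapprox M/U$ pairs. We may therefore take $\mathfrak m=M/U$.
\end{proof}

Next we consider the mean. Up to a factor $O(\cL^4)$ from the sum over $\sigma$, it is
\begin{equation}\label{eq:Mean}
W\int_0^1|\widehat\phi(\theta)|^2T_\theta\,d\theta,\qquad T_\theta(j,j')=\frac1W\sum_{m\sim M}e(m(j-j')\theta).
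\end{equation}
Put $R_0=\min(M,R)$. Each $T_\theta$ is positive semidefinite, and by \eqref{eq:Vin}
\begin{equation}\label{eq:Ttheta}
\tr T_\theta\lessapprox1,\qquad\|T_\theta\|_\op\lessapprox h_W(\theta)^{-1}+R_0^{-1}.
\end{equation}

\begin{lmm}[Large and small singular values]\label{lmm:Spectral}
Let $\phi$ be $P$-minor, and suppose that $V=M_1M_2/M\ge1$. Take either
\begin{enumerate}
\item[(a)] $\lambda=\|\phi\|^2/R_0+P^{2\beta-1}$ and $\cH=\|\phi\|^4/V$, or
\item[(b)] $\lambda=\|\phi\|^2/R_0$ and $\cH=\|\phi\|^4/V+P^{4\beta-1}$.
\end{enumerate}
Then there are orthogonal projections $\Pi_\xi$ such that
\[
\E_\xi\sup_{\max|b_j|\le1}|\cB_\xi(1-\Pi_\xi)\mathbf b|^2\lessapprox R\lambda,\qquad\E_\xi\|\cB_\xi\Pi_\xi\cB_\xi^*\|_\HS^2\lessapprox\cH.
\]
There are also diagonal matrices $\Delta_\xi\ge1$ such that
\begin{equation}\label{eq:Scaled}
\E_\xi\tr\Delta_\xi\lessapprox R,\qquad\E_\xi\|\cB_\xi\Delta_\xi^{-1}\cB_\xi^*\|_\HS^2\lessapprox\frac{\|\phi\|^4}{\min(V,R)}+P^{4\beta-1}.
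\end{equation}
\end{lmm}

\begin{proof}
Write $\Gamma^0=\Gamma^1+\Gamma^2$, where $\Gamma^1$ comes from the $\theta$ in \eqref{eq:Mean} with $h_W(\theta)>R_0$. We split $\Gamma^2$ dyadically by height, and use Lemma \ref{lmm:Mass} and \eqref{eq:Ttheta}. A positive semidefinite matrix $F$ has $\|F\|_\HS^2\le\|F\|_\op\tr F$. This gives
\[
\|\Gamma^1\|_\op\lessapprox\frac{\|\phi\|^2}{R_0},\quad\|\Gamma^1\|_\HS^2\lessapprox\frac{\|\phi\|^4}{R_0},\quad\|\Gamma^2\|_\op\lessapprox P^{2\beta-1},\quad\|\Gamma^2\|_\HS^2\lessapprox P^{4\beta-1}.
\]
In the notation of the previous proof, we also have
\[
\E_\xi\tr\Gamma_\xi\lessapprox\frac1{WM_1M_2}\sum_{m\sim M}\ \sum_{|n|\ll\cL^5N}g_0(\lfloor mn/M_1\rfloor)\lessapprox\|\phi\|^2.
\]
Indeed, $n=0$ contributes $\lessapprox\|\phi\|^2/V$, and \eqref{eq:DivWeight} handles the other terms.

For \eqref{eq:Scaled}, take $\Delta_\xi(j,j)=1+R\,\Gamma_\xi(j,j)/\|\phi\|^2$. The norm in question is that of $\Delta_\xi^{-1/2}\Gamma_\xi\Delta_\xi^{-1/2}$. The diagonal entries of this matrix are at most $\|\phi\|^2/R$, and its other entries are no larger in modulus than those of $\Gamma^0+E_\xi$. Since $V\le M$, Lemma \ref{lmm:Variance} gives the bound.

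In case (a) put $D=\operatorname{diag}\Gamma_\xi+\|\Gamma^0\|_\op+\lambda$ and $E=E_\xi$. In case (b) put $D=\operatorname{diag}\Gamma_\xi+\|\Gamma^1\|_\op+\lambda$ and $E=E_\xi+\Gamma^2$. Then $D$ is diagonal and
\[
\Gamma_\xi\le D+E,\qquad\E_\xi\tr D\lessapprox R\lambda,\qquad\E_\xi\|E\|_\HS^2\lessapprox\cH.
\]
Divide the columns into $O(\cL)$ classes, on each of which $D(j,j)\in(d/2,d]$ for some $d$. The corresponding principal submatrices satisfy $\Gamma_d\le d+E_d$. Let $\Pi_d$ project onto the eigenvectors of $\Gamma_d$ with eigenvalue greater than $2d$. Then
\[
0\le\Pi_d\Gamma_d\Pi_d\le2\Pi_d(\Gamma_d-d)\Pi_d\le2\Pi_dE_d\Pi_d,
\]
so $\|\Pi_d\Gamma_d\Pi_d\|_\HS\le2\|E\|_\HS$. Put $\Pi_\xi=\bigoplus_d\Pi_d$. The triangle inequality over the classes gives $\|\cB_\xi\Pi_\xi\cB_\xi^*\|_\HS\lessapprox\|E\|_\HS$ and $|\cB_\xi(1-\Pi_\xi)\mathbf b|^2\lessapprox\tr D$.
\end{proof}

\section{Bilinear sums}\label{sec:Bilinear}
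We now prove Propositions \ref{prpstn:One}--\ref{prpstn:Two}, beginning with the digits outside the windows. Put $M_1=\min(U,M)$ and $M_2=\min(U',M)$. For $0\le n'<U$ and $0\le n''<U'$ define
\begin{align*}
u_m&=\nu_{1,U}(mn'\bmod U),&s&=\lfloor n'M_1/U\rfloor,\\
u_m'&=\sum_{|\sigma|\le\cL^4}\nu_{X/U',U'}(\lfloor mn''/M\rfloor+\sigma),&s'&=n''\bmod M_2.
\end{align*}
The maps $n'\mapsto mn'\bmod U$ and $n''\mapsto\lfloor mn''/M\rfloor$ are injective. So for each $m\sim M$ we have
\begin{equation}\label{eq:Outer}
\E_{n'}u_m\le1,\qquad u_m\le U^{\beta-\delta},\qquad\E_{n''}u_m'\lessapprox1,\qquad u_m'\lessapprox U'^{\beta-\delta}.
\end{equation}
Let $\bar u_m$ be the mean of $u_m$ over the $n'$ with a given $s$, and let $\bar u_m'$ be the mean of $u_m'$ over the $n''$ with a given $s'$.

\begin{lmm}[Outer digits]\label{lmm:Outer}
There is a set $\mathcal E$ of $O(MX^{-\epsilon/2})$ integers such that, for $m\sim M$ outside $\mathcal E$ and all $U,U'$ satisfying \eqref{eq:Standing},
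\[
\E_s\bar u_m^2\lessapprox\cR:=M_1U^{\beta-1},\qquad\E_{s'}\bar u_m'^2\lessapprox\cR':=M_2U'^{\beta-1}.
\]
\end{lmm}

\begin{proof}
If $U\le M$, the first bound follows from \eqref{eq:Outer}. If $U>M$, then
\[
\E_s\bar u_m^2\le\frac M{U^2}\sum_{|t|<U/M}\ \sum_{0\le x<U}\nu_{1,U}(x)\,\nu_{1,U}((x+mt)\bmod U).
\]
The term $t=0$ contributes at most $\cR$. For $t\ne0$, the products $mt$ cover each class modulo $U$ at most $O(X^\epsilon)$ times, so these terms contribute $O(X^\epsilon)$ on average over $m$. Since $\cR\gg1$ by \eqref{eq:Standing}, we have $\E_s\bar u_m^2\le X^{2\epsilon}\cR$ for all but $O(MX^{-\epsilon})$ values of $m$. Here $X^{2\epsilon}\lessapprox1$ because $Z>M$.

The second bound is proved in the same way, since adding $Mt$ to $n''$ adds $mt$ to $\lfloor mn''/M\rfloor$. There are $O(\cL)$ possible values of $U$ and $U'$, and we take the union of the exceptional sets.
\end{proof}

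\begin{proof}[Proof of Proposition \ref{prpstn:One}]
Write $n=n'+U(j+Rn'')$ with $0\le j<R$. Then
\[
f(mn)=u_m\sum_y\nu_{X/U',U'}(y)\phi(z+mj),\qquad z=\lfloor mn'/U\rfloor+mRn''-Wy.
\]
Only $z\ll\cL^3W$ contribute, and for these $y=mn''/M+O(\cL^3)$. With $\xi=s/M_1+Rs'$ we have $z\equiv\lfloor m\xi\rfloor+O(1)\pmod W$, so $W^{-1/2}\phi_{m,z}$ is a row of $\cB_\xi$. Hence
\begin{equation}\label{eq:Matrix}
\Sigma(f)=W^{-1/2}\,\E_{n',n''}\langle\cB_\xi\mathbf b,\mathbf a\rangle.
\end{equation}
Here $\mathbf b$ has at most $R$ non-zero entries, each of modulus at most 1. The entries of $\mathbf a$ in the rows belonging to $m$ are bounded by $v_m=u_mu_m'$. By \eqref{eq:Outer} we have $\E_{n',n''}v_m^2\lessapprox Z^{\beta-\delta}$.

Apply Lemma \ref{lmm:Spectral}(a). By Cauchy--Schwarz, the square of the contribution of $(1-\Pi_\xi)\mathbf b$ to \eqref{eq:Matrix} is $\lessapprox Z^{\beta-\delta}\lambda$. This gives the first two terms of the proposition.

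For the rest, put $F=\cB_\xi\Pi_\xi\cB_\xi^*$ and $\bar v_m=\bar u_m\bar u_m'$. Let $\iota_1,\iota_2$ run over the rows, and let $m_1,m_2$ be the values of $m$ to which they belong. With the convention $0/0=0$, we have
\begin{align*}
\frac1W|\langle\cB_\xi\Pi_\xi\mathbf b,\mathbf a\rangle|^2&\le\frac1M\sum_{\iota_1,\iota_2}v_{m_1}v_{m_2}|F(\iota_1,\iota_2)|\\
&\lessapprox(\E_mv_m\bar v_m)^{1/2}(\E_mv_m^2)^{1/2}\Bigl(\sum_{\iota_1,\iota_2}\frac{v_{m_1}}{\bar v_{m_1}}|F(\iota_1,\iota_2)|^2\Bigr)^{1/2},
\end{align*}
where all values of $m$ are restricted to lie outside $\mathcal E$. The matrix $F$ depends only on $\xi$, and for fixed $\xi$ the ratio $v_m/\bar v_m$ has mean at most 1. So the three bracketed expressions have averages over $n',n''$ which are $\lessapprox\cR\cR'$, $Z^{\beta-\delta}$ and $\cH$ respectively. By H\"older's inequality, the fourth power of this contribution is
\[
\lessapprox\cR\cR'Z^{\beta-\delta}\frac{M\|\phi\|^4}{M_1M_2}=Z^{-\delta}S^2\frac MZ.\qedhere
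\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prpstn:Sparse}]
The spectrum of $\phi$ lies in the arcs $|\theta-a/r|\ll P/(rW)$ with $(a,r)=1$ and $r\ll P$. These arcs are separated by $\gg P^{-2}$, which is much larger than $1/W$. Using the cutoffs of Section \ref{sec:TypeII}, we write $\phi=\sum_r\phi^{(r)}$, where $\phi^{(r)}$ has its spectrum in the arcs with denominator $r$. Then $\sum_r\|\phi^{(r)}\|^2\ll\|\phi\|^2$.

We start from \eqref{eq:Matrix}, where $\mathbf a$ is supported on rows with $z\ll\cL^3W$. For these rows the sequence $j\mapsto\phi^{(r)}(z+mj)$ on $\Z$ is supported in $|j|\le J$. Its spectrum lies in $m$ times that of $\phi^{(r)}$, and so in the set
\[
\mathfrak N_d=\bigcup_{(a,d)=1}\Bigl\{\theta:\Bigl|\theta-\frac ad\Bigr|\ll\frac P{dR}\Bigr\},\qquad d=\frac r{(r,m)}.
\]
The sets $\mathfrak N_d$ with $d\ll P$ are symmetric, and they are disjoint since $P^2=o(R)$. Let $\mathbf b_d\in\ell^2(\Z)$ be the Fourier projection of $\mathbf b$ onto $\mathfrak N_d$, so that $\sum_d|\mathbf b_d|^2\le R$. We have
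\[
\phi_{m,z}\cdot\mathbf b=\sum_r\phi^{(r)}_{m,z}\cdot\mathbf b_{r/(r,m)}.
\]
For a given $m$, each $d$ arises from at most $\tau(m)$ values of $r$. By Cauchy--Schwarz,
\[
|\phi_{m,z}\cdot\mathbf b|^2\le\tau(m)R\sum_r\sum_{d\mid r}\frac{|\phi^{(r)}_{m,z}\cdot\mathbf b_d|^2}{|\mathbf b_d|^2}.
\]
We insert this in \eqref{eq:Matrix} and apply Cauchy--Schwarz again, keeping $\tau(m)$ with the entries of $\mathbf a$. Since $\tau(r)\lessapprox1$, we obtain
\[
|\Sigma(f)|^2\lessapprox Z^{\beta-\delta}\sum_r\E_\xi\|\Gamma_\xi^{(r)}\|_\op,
\]
where $\Gamma_\xi^{(r)}$ is the Gram matrix of $\phi^{(r)}$. By \eqref{eq:Mean}, \eqref{eq:Ttheta} and the second part of Lemma \ref{lmm:Variance},
\[
\E_\xi\|\Gamma_\xi^{(r)}\|_\op\lessapprox\|\phi^{(r)}\|^2(P^{-1}+U^{-1/2}).
\]
Summing over $r$ and recalling that $Z=U^2$ gives the result.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prpstn:Two}]
This time we write
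\[
n=n'+U\bigl(j+Rn_1+W(j'+R'n'')\bigr),\qquad0\le j<R,\quad0\le n_1<M,\quad0\le j'<R'.
\]
Then
\[
f(mn)=u_m\sum_{c,y}\nu_{X/U',U'}(y)\,\phi(z+mj)\,\phi'(z'+mj'),
\]
where
\[
z=\lfloor mn'/U\rfloor+mRn_1-Wc,\qquad z'=c+mR'n''-W'y.
\]
Only terms with $c=\lfloor mn_1/M\rfloor+\sigma$ and $y=\lfloor mn''/M\rfloor+\sigma'$ for some $\sigma,\sigma'\ll\cL^3$ contribute. We fix $\sigma$ and $\sigma'$. It remains to bound
\begin{equation}\label{eq:Triple}
\E_n\frac1M\sum_{m\sim M}\alpha_mb_n\,\phi_{m,z}(j)\,\phi'_{m,z'}(j'),
\end{equation}
where $|\alpha_m|\le|a_m|u_mu_m'$, and $\alpha_m,z,z'$ do not depend on $j$ or $j'$.

Up to normalization, $\phi_{m,z}$ is a row of the matrix $\cB_\xi$ for $\phi$ with parameters $(M_1,M)$ and $\xi=s/M_1+Rn_1$. Similarly $\phi'_{m,z'}$ is a row of the matrix $\cB'_{\xi'}$ for $\phi'$ with parameters $(M,M_2)$ and $\xi'=n_1/M+R's'$. The values of $V$ in Lemma \ref{lmm:Spectral} are thus $M_1$ and $M_2$.

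For part (1), apply Lemma \ref{lmm:Spectral}(b) to both windows. Abbreviating the two row vectors by $\mathbf x$ and $\mathbf x'$, we split the product in \eqref{eq:Triple} as
\[
(\mathbf x(1-\Pi))_j\,\mathbf x'_{j'}+(\mathbf x\Pi)_j\,(\mathbf x'(1-\Pi'))_{j'}+(\mathbf x\Pi)_j\,(\mathbf x'\Pi')_{j'}.
\]
Fix $m,n',n''$. The integers $z'+mj'$ are distinct as $(n_1,j')$ varies, so $\E_{n_1,j'}|\mathbf x'_{j'}|^2\le\|\phi'\|^2$. Also $z+mj$ is congruent modulo $W$ to $m(j+Rn_1)$ plus a constant, and $(m,W)=1$. Hence
\[
\E_{n_1,j}|(\mathbf x\Pi)_j|^2\le\frac1W\sum_{n_1}\sum_{|j|\le J}|\phi(z+mj)|^2\lessapprox\|\phi\|^2.
\]
We apply Cauchy--Schwarz to the first term with the sum over $j$ inside, and to the second with the sum over $j'$ inside. By \eqref{eq:Outer}, the squares of their contributions are
\begin{equation}\label{eq:SmallPart}
\lessapprox Z^{\beta-\delta}\lambda\|\phi'\|^2\qquad\text{and}\qquad\lessapprox Z^{\beta-\delta}\lambda'\|\phi\|^2.
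\end{equation}
Both are $\lessapprox Z^{-\delta}$, since $Z^\beta\|\phi\|^2\|\phi'\|^2\le X^\beta\ll\min(M,R,R')$.

For the third term, let $F_\xi(m_1,m_2)$ be the largest modulus of an entry of $\cB_\xi\Pi_\xi\cB_\xi^*$ in the rows and columns belonging to $m_1$ and $m_2$. Define $F'_{\xi'}$ similarly. We apply Cauchy--Schwarz in $n$, extend the sums over $j$ and $j'$ to all columns, and expand the square. This bounds the square of the contribution by
\[
\sum_{m_1,m_2\notin\mathcal E}\E_{n_1}\bigl(\E_{n'}u_{m_1}u_{m_2}F_\xi(m_1,m_2)\bigr)\bigl(\E_{n''}u'_{m_1}u'_{m_2}F'_{\xi'}(m_1,m_2)\bigr).
\]
By \eqref{eq:Outer} and Lemma \ref{lmm:Outer}, the first inner average is at most
\[
U^{\beta-\delta}\,\E_s\bar u_{m_1}F_\xi(m_1,m_2)\lessapprox U^{\beta-\delta}\cR^{1/2}\bigl(\E_sF_\xi(m_1,m_2)^2\bigr)^{1/2},
\]
and likewise for the second. Cauchy--Schwarz in $m_1,m_2,n_1$ now gives the bound
\begin{equation}\label{eq:LargePart}
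\lessapprox Z^{-\delta}(U^{2\beta}\cR\cH)^{1/2}(U'^{2\beta}\cR'\cH')^{1/2}.
\end{equation}
Since $\cR/M_1=U^{\beta-1}$ and $\cR\le U^\beta$, we have $U^{2\beta}\cR\cH\le\cC$, and similarly for $\cC'$. This proves part (1).

For part (2), we apply Lemma \ref{lmm:Spectral}(a) to $\phi$ and do not split $\mathbf x'$. The first bound of \eqref{eq:SmallPart} becomes $Z^{-\delta}(1+(X/W)^\beta P^{2\beta-1})$. In the remaining term, let $\Delta=\Delta_{\xi'}$ be the matrix from \eqref{eq:Scaled} for $\phi'$. We replace $\mathbf x'$ by $\mathbf x'\Delta^{-1/2}$ and $b_n$ by $b_n\Delta(j',j')^{1/2}$. The new coefficients have mean square $\lessapprox1$, which is all that the proof of \eqref{eq:LargePart} requires. Since $R'\gg U'\ge M_2$, the bound \eqref{eq:Scaled} allows the same value of $\cH'$ as before. Now $U^{2\beta}\cR\cH=\cC_0$, and part (2) follows.
\end{proof}

This completes the proof of Proposition \ref{prpstn:TypeII}, and hence of Theorem \ref{thrm:Main}.

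\end{document}
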